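# Zimmer's conjecture for birational actions of cocompact lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a cocompact lattice in a simple Lie group of real rank $r\ge2$. Suppose Γ acts birationally on a variety of dimension $d$ over an algebraically closed field of any characteristic. We prove that the action has finite image if $d<r$. If $d=r$, it has finite image or is conjugate to a projective linear action on $\mathbb P^r$. Together with the theorem of Cantat and Xie on non-uniform lattices, this settles the birational Zimmer conjecture over $\mathbb C$. The main tool is the square inequality for mixed volumes, applied to nef divisors.

## 1. Introduction

Throughout, $G$ is a connected real Lie group with simple Lie algebra $\mathfrak g$, finite center and real rank $r\ge 2$. The variety $X$ is irreducible and projective, of dimension $d$, over an algebraically closed field $F$. For a fixed ample divisor $L$, the degree of $f\in\operatorname{Bir}(X)$ is $\deg f=(f^*L\cdot L^{d-1})$.

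The birational version of Zimmer's conjecture predicts that if a lattice in $G$ has a homomorphism to $\operatorname{Bir}(X)$ with infinite image, then $d\ge r$.

### Previous results

- For automorphisms of compact Kähler manifolds, the bound is due to Cantat [C1]; see also Cantat–Zeghib [CZ].
- Birational actions on surfaces were treated by Déserti [D] and Cantat [C2]. Zhao [Z] recently proved regularizability on surfaces for all higher rank lattices.
- In arbitrary dimension the best result is that of Cantat and Xie [CX, Theorems A and B]. Over $\mathbb C$, they prove $d\ge r$ for **non-cocompact** lattices. They also show that $X$ is rational if $\mathrm{SL}_{d+1}(\mathbb Z)$ acts faithfully.

The $p$-adic method of [CX] uses characteristic zero and the congruence subgroup property. For cocompact lattices that property remains open in general, notably for lattices in $\mathrm{SL}_n(\mathbb R)$ arising from division algebras; see [Rap].

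### New results

Let $\Sigma$ be the restricted root system of $G$, with $BC_r$ replaced by its subsystem $C_r$. We use three integers.

- $\ell(G)$ is the minimum, over simple roots $\alpha$, of the number of roots of $\Sigma$ in which $\alpha$ has coefficient $1$.
- $w(G)$ is the least size of a nonzero orbit of the Weyl group of $\Sigma$.
- $m(G)$ is the least positive dimension of a flag variety of a simple factor of $\mathfrak g_{\mathbb C}$.

| $\Sigma$ | $A_r$ | $B_r$ | $C_r$ | $D_r\ (r\ge4)$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|---|---|---|---|
| $\ell$ | $r$ | $r$ | $2r-2$ | $2r-2$ | 16 | 24 | 30 | 6 | 2 |
| $w$ | $r+1$ | $2r$ | $2r$ | $2r$ | 27 | 56 | 240 | 24 | 6 |
| $m$ ($G$ split or complex) | $r$ | $2r-1$ | $2r-1$ | $2r-2$ | 16 | 27 | 57 | 15 | 5 |

In particular, $r\le\ell(G)<w(G)$.

**Theorem A.** *Let $\Gamma<G$ be a cocompact lattice and $\rho:\Gamma\to\operatorname{Bir}(X)$ a homomorphism. If $d\le \ell(G)$, then $\sup_{\gamma\in\Gamma}\deg\rho(\gamma)<\infty$.*

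**Theorem B.** *Under the same hypotheses, suppose that $\rho(\Gamma)$ is infinite. Then $\operatorname{char}F=0$ and $d\ge m(G)$. If $d=m(G)$, the action is birationally conjugate to an action by automorphisms of a flag variety.*

**Corollary C.** *Let $\Gamma<G$ be a cocompact lattice and $\rho:\Gamma\to\operatorname{Bir}(X)$ a homomorphism.*

1. *If $d<r$, then $\rho(\Gamma)$ is finite.*
2. *If $d=r$ and $\rho(\Gamma)$ is infinite, then $\operatorname{char}F=0$ and $\mathfrak g$ is $\mathfrak{sl}_{r+1}(\mathbb R)$ or $\mathfrak{sl}_{r+1}(\mathbb C)$. Moreover, a birational map $X\dashrightarrow\mathbb P^r$ conjugates $\rho(\Gamma)$ into $\mathrm{PGL}_{r+1}(F)$.*

Combined with [CX], part 1 proves the conjecture over $\mathbb C$ for **every** lattice in $G$.

Every lattice acts with infinite image on a complex flag variety of dimension $m(G)$. Theorem B therefore gives the exact minimal dimension for cocompact lattices in split or complex groups of types $A$, $C$, $D$ and $E_6$. We do not determine it for every $G$, and we do not treat non-cocompact lattices in positive characteristic.

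### Method

Averkov, Borger and Soprunov [ABS] showed that chaining the *square inequality*
$$V(A,A,\mathcal D)\,V(B,C,\mathcal D)\le 2\,V(A,B,\mathcal D)\,V(A,C,\mathcal D)$$
controls mixed volumes, up to dimensional constants, far better than chaining Aleksandrov–Fenchel inequalities. The inequality itself appears in [BGL, Lemma 5.1]. We use this idea twice for nef divisors.

The first chain gives an exchange inequality (Lemma 1). Combined with the averaging strategy of Brown, Fisher and Hurtado [BFH], it forces subexponential degree growth.

The second chain, for differences of nef classes, gives a moment estimate (Lemma 2). It allows us to compare spherical means of the degree, in the spirit of Lafforgue's proof of strong property (T) [Laf]. This turns subexponential growth into boundedness.

Related approximate exchange inequalities appear in [ALOVV], and iterated Cauchy–Schwarz estimates are familiar in pluripotential theory [Bł]. Hu [H] recently used a related Ptolemy inequality to study the iterates of a single map.

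Theorem A is trivial for $d\le1$, so we assume $d\geq2$ in Sections 2–6.

## 2. Two consequences of the square inequality

Let $\mathcal N$ be the direct limit of the spaces $N^1(X')_{\mathbb R}$ over the normal projective birational models $X'$ of $X$. The group $\operatorname{Bir}(X)$ acts linearly on $\mathcal N$, preserving nef classes and intersection numbers. Put
$$\mathcal P=\{A\in\mathcal N\text{ nef}:(A^d)\ge1\},\qquad \deg(A|P)=(A\cdot P^{d-1}).$$

We use the Hodge index theorem and the Khovanskii–Teissier inequalities, which hold in every characteristic [Laz, §1.6]. The latter give, for classes in $\mathcal P$,
$$(A_1\cdots A_d)\ge1,\qquad \deg(P|A)\le\deg(A|P)^{d-1}.\tag{1}$$
In particular $\mathcal P$ is convex.

Let $\Omega$ be a product of $d-2$ nef classes. By the Hodge index theorem, the form $q(x,y)=(x\,y\,\Omega)$ has at most one positive eigenvalue. If $P$ is nef and $q(P,P)>0$, it follows that
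$$Q(x,y)=q(x,P)q(y,P)-q(x,y)q(P,P)$$
is positive semidefinite. Thus
$$q(x,x)\,q(P,P)\le q(x,P)^2.\tag{2}$$
For nef $H$ we have $Q(H,H)\le q(H,P)^2$. The Cauchy–Schwarz inequality for $Q$ then gives, for every $x\in\mathcal N$,
$$q(P,P)\,|q(x,H)|\le q(H,P)\Big(|q(x,P)|+\sqrt{q(x,P)^2-q(x,x)q(P,P)}\Big).\tag{3}$$
For nef $x$ this yields the square inequality
$$q(P,P)\,q(x,H)\le2\,q(x,P)\,q(H,P).\tag{$\square$}$$

Put $\kappa=4^{d-1}$.

**Lemma 1 (exchange).** *Let $B_0,\dots,B_d$ be big and nef, and let $\Theta$ be a product of $d-1$ big and nef classes. Write $[i]=(\prod_{j\ne i}B_j)$. Then*
$$(B_0\Theta)\,[0]\le\kappa\max_{i\ge1}\,(B_i\Theta)\,[i].$$

*Proof.* We prove by induction on $k\geq2$ the same statement, with constant $4^{k-1}$, for every $k$-linear form obtained by fixing $d-k$ big and nef factors.

The statement is invariant under rescaling each $B_i$. Replacing $B_i$ by $[i]B_i$, we may assume that all $[i]$ equal the same number $s>0$.

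For $k=2$, put $P=B_1+B_2$. Then $(P^2)\ge2s$ and $(B_0P)=2s$. By $(\square)$,
$$(B_0\Theta)\le2(P\Theta)\le4\max_{i=1,2}(B_i\Theta).$$

For $k\ge3$, let $H$ be one factor of $\Theta$, and put $p_{ij}=(H\prod_{l\ne i,j}B_l)$. For distinct $i,j\ge1$, apply the case $k=2$ to $B_0,B_i,B_j$, with the other $B_l$ fixed. This gives
$$p_{ij}\le4\max(p_{0i},p_{0j}).$$
Choose $j\ge1$ maximizing $p_{0j}$. Apply the case $k-1$ to the classes $B_i$ with $i\ne j$, with $H$ fixed:
$$(B_0\Theta)\,p_{0j}\le4^{k-2}\max_{i\ne0,j}(B_i\Theta)\,p_{ij}\le4^{k-1}p_{0j}\max_{i\ge1}(B_i\Theta).\qquad\blacksquare$$

Choosing $i$ with $[i]$ maximal, we see that any $B_0,\dots,B_d\in\mathcal P$ admit an index $i$ such that
$$\deg(B_i|M)\le\kappa\max_{j\ne i}\deg(B_j|M)\quad\text{for all }M\in\mathcal P.\tag{4}$$
Taking $B_1=\dots=B_d=P\in\mathcal P$ gives the Siu-type inequality $(A\Theta)\le\kappa\deg(A|P)(P\Theta)$. Hence, for classes in $\mathcal P$,
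$$\deg(A|M)\le\kappa\deg(A|P)\deg(P|M),\qquad (A_1\cdots A_d)\le\kappa^{d-1}\prod_i\deg(A_i|P).\tag{5}$$

For $D\ge\max(2,(L^d))$, let $\mathcal P_D=\{A\in\mathcal P:\deg(A|L)\le D\}$. This is a convex set containing $L$.

**Lemma 2 (moments).** *There are $C,\tau>0$, depending only on $d$, with the following property. Let $A_0,A_1,M$ be random elements of $\mathcal P_D$ lying in a finite-dimensional subspace, with arbitrary joint distribution. Put $x=A_1-A_0$ and let $0<\varepsilon\le1$. Suppose that*
$$\mathbb E\big[(xL^{d-1})^2\big]\le\varepsilon\qquad\text{and}\qquad|\mathbb E\,(x^2\Omega)|\le\varepsilon$$
*for every monomial $\Omega$ of degree $d-2$ in $L,A_0,A_1$. Then*
$$\mathbb E\,|(xM^{d-1})|\le D^C\varepsilon^\tau.$$

*Proof.* Call a nonnegative random variable *small* if its expectation is at most $D^C\varepsilon^\tau$ for some $C,\tau>0$ depending only on $d$. Smallness is preserved by sums, square roots and multiplication by $D^{O(1)}$. By (1) and (5), every product of $d$ classes of $\mathcal P_D$ lies in $[1,D^{O(1)}]$.

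Give $L$ weight $0$, each $A_i$ weight $1$, and $M$ weight $2$. We show by induction on total weight that $|(x\Theta)|$ is small for every monomial $\Theta$ of degree $d-1$ in these four symbols. For weight $0$ this follows from the first hypothesis.

Otherwise write $\Theta=H\Omega$, where $H$ is a factor of largest weight. Inequality (3) with $P=L$ gives
$$|(x\Theta)|\le D^{O(1)}\Big(|(xL\Omega)|+\sqrt{(x^2\Omega)_-}\Big),$$
where $t_\pm=\max(\pm t,0)$. The term $|(xL\Omega)|$ is small by induction. It remains to treat $(x^2\Omega)_-$.

If $H=M$, then $(x^2\Omega)=(xA_1\Omega)-(xA_0\Omega)$, and induction applies to both terms.

If $H=A_i$, then $\Omega$ does not contain $M$, so $|\mathbb E(x^2\Omega)|\le\varepsilon$. By (2),
$$(x^2\Omega)_+\le(xL\Omega)^2\le D^{O(1)}|(xL\Omega)|.$$
So the positive part is small, and therefore the negative part is small too. ∎

## 3. Passing from Γ to G

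By Borel–Tits [BT, Théorème 7.2], $\mathfrak g$ contains a split simple subalgebra $\mathfrak g'$ of rank $r$ with root system $\Sigma$. Let $G'<G$ be the corresponding connected subgroup. It is closed and has finite center.

Choose a Cartan involution $\theta$ of $\mathfrak g$ preserving $\mathfrak g'$, with maximal compact subgroup $K<G$. Let $\mathfrak a$ be a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$ in $\mathfrak g'$. Since $\dim\mathfrak a=r$, we have $G=K\exp(\mathfrak a)K$. We give $\mathfrak g$ the usual $K$-invariant inner product defined by $\theta$. For $h\in G$, let $|h|$ be the distance from $K$ to $hK$ in $G/K$.

The root spaces $\mathfrak g'_\beta$ are mutually orthogonal lines. Put $U_\beta=\exp\mathfrak g'_\beta$. The group $S_\beta=\langle U_\beta,U_{-\beta}\rangle$ contains an element of $K$ that induces the reflection $s_\beta$ on $\mathfrak a$.

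Let Γ act on $\mathcal N$ by $\gamma A=\rho(\gamma^{-1})^*A$. The space $Y=\Gamma\backslash G$ is compact. So there is a right $K$-invariant function $\psi\in C_c^\infty(G)$ with $\psi\geq0$ and $\sum_\gamma\psi(\gamma^{-1}g)=1$ for all $g$. Define
$$B(g)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}g)\,\gamma L\in\mathcal P.$$
Then $B(\gamma gk)=\gamma B(g)$ for $\gamma\in\Gamma$ and $k\in K$. Uniformly in $g\in G$ and $Z\in\mathfrak g$,
$$\sum_\gamma|\psi(\gamma^{-1}g\exp Z)-\psi(\gamma^{-1}g)|=O(\|Z\|).\tag{6}$$

Put
$$c(g,g')=\log\big(\kappa\deg(B(g')|B(g))\big)\ge0.$$
This function is continuous, invariant under the diagonal action of Γ, and right $K$-invariant in each variable. By (1) and (5),
$$c(g,g'')\le c(g,g')+c(g',g''),\qquad c(g',g)\le d\,c(g,g'),\tag{7}$$
and
$$c(1,\gamma)=\log\deg(\gamma L|L)+O(1).\tag{8}$$
To prove Theorem A, it suffices to bound $c(1,\gamma)$.

## 4. Subexponential growth

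**Proposition 3.** *If $d<w(G)$, then $\max_g c(g,gh)=o(|h|)$ as $|h|\to\infty$.*

We use the following case of results of Ratner [Rat] and Mozes [Mo].

> **(R)** A probability measure on $Y$ that is invariant under $\exp\mathfrak a$ and $U_\beta$ is invariant under $S_\beta$.

Since the center of $G$ lies in $K$, the functions $c(g,gh)$ descend to the adjoint group. Thus (R) is needed only for linear groups.

*Proof of Proposition 3.* For $u\in\mathfrak a$ and $y=\Gamma g$, write $c_t^u(y)=c(g,g\exp tu)$. For an $\exp(\mathbb Ru)$-invariant probability measure $\nu$ on $Y$, subadditivity allows us to define
$$\chi_\nu(u)=\lim_{t\to\infty}\frac1t\int c^u_t\,d\nu=\inf_{t>0}\frac1t\int c_t^u\,d\nu.$$
This is upper semicontinuous in $\nu$.

If $\nu$ is $\exp\mathfrak a$-invariant, then $\chi_\nu$ is subadditive and positively homogeneous, and $\chi_\nu(-u)\le d\chi_\nu(u)$. Hence $\chi_\nu$ is continuous and its zero set $Z_\nu$ is a linear subspace. Call such a measure *expanding* if $Z_\nu\ne\mathfrak a$.

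Suppose $z$ commutes with $\exp(\mathbb Ru)$. By (7), $|c_t^u(yz)-c_t^u(y)|$ is bounded independently of $t$ and $y$, locally uniformly in $z$. Averaging $\nu$ over a compact set of such $z$ therefore does not change $\chi_\nu(u)$. This gives the following principle.

> **Averaging.** Let $J\cong\mathbb R^n$ be a subgroup commuting with $\exp(\mathbb Ru)$. Any weak limit $\nu'$ of the averages of $\nu$ over growing balls in $J$ is invariant under $J$ and $\exp(\mathbb Ru)$, and $\chi_{\nu'}(u)\ge\chi_\nu(u)$. Invariance under any subgroup normalized by $J$ is preserved.

Assume that the proposition fails.

*Step 1: there is an expanding measure.* By (7) and the Cartan decomposition, some vector $u$ in a basis of $\mathfrak a$ satisfies $\lim_t t^{-1}\max c_t^u>0$. Let $y_n$ maximize $c_n^u$, and let $\nu$ be a weak limit of the uniform measures on the segments $y_n\exp([0,n]u)$.

Fix $t>0$. Cutting $[0,n]$ at the points of $s+t\mathbb Z$ and averaging over $s\in[0,t]$ gives
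$$c_n^u(y_n)\le\frac1t\int_0^n c_t^u(y_n\exp su)\,ds+O_t(1).$$
Thus $\chi_\nu(u)>0$. Averaging over $\exp\mathfrak a$ produces an expanding measure.

*Step 2: there is a $G'$-invariant expanding measure.* Suppose $\nu$ is expanding and $\beta$ is a root with $Z_\nu\ne\ker\beta$. Choose $u\in\ker\beta\setminus Z_\nu$, and average first over $U_\beta$ and then over $\exp\mathfrak a$. The result is expanding and $U_\beta$-invariant. We call this operation *adding $\beta$*.

The long roots span $\mathfrak a^*$ and $r\ge2$, so we can add some long root $\eta$. Let
$$\Psi=\{\beta\in\Sigma:\beta(\eta^\vee)>0\}.$$
Every $\beta\in\Psi\setminus\{\eta\}$ has $\beta(\eta^\vee)=1$, so the sum of two elements of $\Psi$ is either $\eta$ or not a root. Consequently, whenever $\eta\in\Psi'\subset\Psi$, the group $U_{\Psi'}=\langle U_\beta:\beta\in\Psi'\rangle$ is normalized by $\exp\mathfrak a$ and by every $U_\beta$ with $\beta\in\Psi$.

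Suppose $\nu$ is expanding and $U_{\Psi'}$-invariant, and let $\beta\in\Psi\setminus\Psi'$. By (R), $\nu$ is $S_\eta$-invariant, so $Z_\nu$ is $s_\eta$-invariant. The hyperplane $\ker\beta$ is not, because $\beta$ is neither proportional nor orthogonal to $\eta$. We can therefore add $\beta$, and this preserves $U_{\Psi'}$-invariance.

Eventually we obtain an expanding $U_\Psi$-invariant measure. By (R), it is invariant under $U_{\pm\beta}$ for all $\beta\in\Psi$. These groups generate $G'$, because the eigenspaces of $\operatorname{ad}\eta^\vee$ with nonzero eigenvalue generate an ideal of $\mathfrak g'$.

*Step 3: contradiction.* By bounded convergence, some $G'$-ergodic component $\nu$ of this measure is expanding. By the Howe–Moore theorem, every $\exp u$ with $u\ne0$ acts ergodically. Kingman's theorem then shows that $c_n^u/n\to\chi_\nu(u)$ in probability. This also holds trivially for $u=0$.

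The function $\chi_\nu$ is invariant under the Weyl group. Let $\lambda>0$ be its maximum on the unit sphere of $\mathfrak a$. Since $w(G)\ge d+1$, this maximum is attained at distinct unit vectors $u_0,\dots,u_d$. Put
$$B_i=B(g\exp nu_i),\qquad M_j=B(g\exp(-nu_j)),$$
where $\Gamma g$ has law $\nu$. By invariance of $\nu$,
$$\frac1n\log\deg(B_i|M_j)\longrightarrow\chi_\nu(u_i+u_j)\quad\text{in probability}.$$
The limit equals $2\lambda$ if $i=j$. If $i\neq j$, it is at most $\lambda\|u_i+u_j\|<2\lambda$. So for some $n$ and $g$ we have $\deg(B_i|M_i)>\kappa\deg(B_j|M_i)$ for all $i\ne j$. This contradicts (4). ∎

## 5. Convergence of spherical means

From now on assume $d\le\ell(G)$. Since $\ell(G)<w(G)$, Proposition 3 applies. Let $\mu$ be the Haar probability measure on $Y$, and define
$$\varphi(h)=\int_Y\big(B(gh)\cdot B(g)^{d-1}\big)\,d\mu(\Gamma g).$$
This function is $K$-bi-invariant.

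Fix a system of simple roots, and let $\xi\in\mathfrak a$ be the vector on which they all equal $1$. Call a quantity *negligible* if it is $O(e^{-\epsilon T})$ as $T\to\infty$, for some $\epsilon>0$.

**Proposition 4.** *For every simple root $\alpha$, every $b\in\mathfrak a$ and every $t\geq0$, the difference*
$$\varphi(\exp(T\xi+b+t\alpha^\vee))-\varphi(\exp(T\xi+b))$$
*is negligible.*

*Proof.* Implied constants may depend on $b$ and $t$. Put $a=\exp(T\xi+b)$. Choose $E\in\mathfrak g'_\alpha$ such that $(E,\alpha^\vee,-\theta E)$ is an $\mathfrak{sl}_2$-triple, and scale the inner product so that $\|E\|=1$. Write $z(u)=\exp(uE)$.

*Step 1: reduction to a unipotent perturbation.* Write $a=a'\exp(s\alpha^\vee)$ with $a'\in\exp\ker\alpha$. Then $a'$ commutes with $S_\alpha$, and $s\ge0$ for large $T$. The matrix
$$\begin{pmatrix}e^s&e^su\\0&e^{-s}\end{pmatrix}$$
has singular values $e^{\pm(s+t)}$ when $e^{2s}u^2=2\cosh(2s+2t)-2\cosh 2s$. This equation has a solution $u=u(T)\in[0,e^t]$. For this $u$,
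$$\varphi(a\exp t\alpha^\vee)=\varphi(az(u)).$$

*Step 2: many independent directions.* Let $V$ be the sum of the spaces $\mathfrak g'_\beta$ for which $\alpha$ has coefficient $1$ in $\beta$. Then $\dim V\ge\ell(G)\ge d$.

Let $\mathfrak l$ be the sum of $\mathfrak a$ and the spaces $\mathfrak g'_\beta$ for which this coefficient is $0$. Let $K_\alpha<K$ be the compact connected subgroup with Lie algebra $\mathfrak l\cap\operatorname{Lie}K$.

The simple root vectors generate all positive root spaces. By the Jacobi identity, $E$ therefore generates $V$ as an $\mathfrak l$-module. Now $\mathfrak l$ is the sum of $\operatorname{Lie}K_\alpha$, $\mathfrak a$ and its negative root spaces, and the last two preserve $\mathbb RE$. Hence the unit vectors
$$E_k=\operatorname{Ad}(k)E,\qquad k\in K_\alpha,$$
span $V$.

It follows that the Gram determinant $\Delta(k_1,\dots,k_d)=\det(\langle E_{k_i},E_{k_j}\rangle)$ is a nonzero real analytic function on the compact connected manifold $K_\alpha^d$. The standard sublevel estimate for analytic functions, a consequence of Weierstrass preparation, gives $\epsilon_0>0$ such that
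$$\operatorname{Haar}\{\Delta<1/R\}=O(R^{-\epsilon_0})\qquad(R\ge1).\tag{9}$$

*Step 3: moving the base point.* Let $1\le R\le e^T$, and let $\sigma$ be uniformly distributed in the unit ball of $V$. Put
$$n_\sigma=\exp\big(Re^{\alpha(\log a)}\sigma\big).$$
Every root occurring in $V$ other than $\alpha$ has height at least $2$. So, for $k\in K_\alpha$,
$$(ka)^{-1}n_\sigma(ka)=\exp\big(R\langle\sigma,E_k\rangle E+W\big),\qquad\|W\|=O(Re^{-T}).$$
The Baker–Campbell–Hausdorff formula is polynomial on the nilpotent algebra spanned by the positive root spaces. Thus, for $i\in\{0,1\}$,
$$n_\sigma\,k\,a\,z(iu)=k\,a\,z\big(R\langle\sigma,E_k\rangle+iu\big)\exp W',\qquad\|W'\|=O(R^pe^{-T}),\tag{10}$$
where $p\geq1$ depends only on $\Sigma$. Fix $R=e^{T/(2p)}$. Then both $\|W'\|$ and $1/R$ are negligible.

Let $g$ range over a relatively compact fundamental domain $\mathcal F$ for Γ. All estimates below are uniform in $g$. Define the random classes
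$$A_i(\sigma)=\int_{K_\alpha}B\big(g\,k\,a\,z(R\langle\sigma,E_k\rangle+iu)\big)\,dk\quad(i=0,1),\qquad M(\sigma)=B(gn_\sigma).$$

Every group element appearing here or in (10) has length $O(T)$. By Proposition 3 and (8), the finitely many classes $\gamma L$ occurring in the corresponding values of $B$ lie in $\mathcal P_D$, where
$$D=e^{o(T)}.$$
By convexity, $A_0$, $A_1$ and $M$ lie in $\mathcal P_D$ as well.

In the integral defining $\varphi(az(iu))$, substitute $gn_\sigma k$ for $g$, and average over $\sigma$ and $k$. We have $B(gn_\sigma k)=M(\sigma)$. By (5) and (6), discarding the factor $\exp W'$ in (10) causes a negligible error. Therefore
$$\varphi(az(u))-\varphi(a)=\int_{\mathcal F}\mathbb E_\sigma\big((A_1-A_0)\cdot M^{d-1}\big)\,d\mu(g)+\text{negligible}.\tag{11}$$

*Step 4: moments of order at most $d$.* Let $j\le d$, and let $\Lambda$ be a $j$-linear form that is bounded by $D^{O(1)}$ on $\mathcal P_D^j$. We claim that
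$$\mathbb E\,\Lambda(A_{i_1},\dots,A_{i_j})-\mathbb E\,\Lambda(A_0,\dots,A_0)\quad\text{is negligible}\tag{12}$$
for all $i_1,\dots,i_j\in\{0,1\}$.

Expand both terms as integrals over $(k_1,\dots,k_d)\in K_\alpha^d$, the last $d-j$ variables being unused. Put $i_l=0$ for $l>j$. By (9), the set where $\Delta<1/R$ makes a negligible contribution.

Elsewhere the inverse Gram matrix has norm $O(R)$. So there is $\zeta\in V$ with
$$R\langle\zeta,E_{k_l}\rangle=i_lu\quad(1\le l\le d),\qquad\|\zeta\|=O(R^{-1/2}).$$
For these fixed $k_1,\dots,k_d$, the first integrand at $\sigma$ equals the second integrand at $\sigma+\zeta$. Translation by $\zeta$ changes the uniform law on the ball by $O(\|\zeta\|)$ in total variation. The two expectations thus differ by $O(D^{O(1)}R^{-1/2})$, which proves (12).

Apply (12) to the forms
$$(x_1,x_2)\mapsto(x_1L^{d-1})(x_2L^{d-1})\qquad\text{and}\qquad(x_1,\dots,x_j)\mapsto(x_1\cdots x_jL^{d-j}).$$
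Expanding $x=A_1-A_0$ shows that the hypotheses of Lemma 2 hold with negligible $\varepsilon$. Since $D=e^{o(T)}$, that lemma shows that the integrand in (11) is negligible. ∎

**Corollary 5.** *The function $\bar c(h)=\int_Y c(g,gh)\,d\mu(\Gamma g)$ is bounded on $G$.*

*Proof.* Since $b$ is arbitrary, Proposition 4 also holds for $t<0$. The simple coroots span $\mathfrak a$, so $\varphi(\exp(T\xi+b))-\varphi(\exp T\xi)$ is negligible for each fixed $b$.

Taking $b=\xi$ shows that $\varphi(\exp T\xi)$ has a finite limit $\varphi_\infty$ along the integers. Hence $\varphi(\exp(T\xi+b))$ has the same limit along the integers, for every $b$.

By Jensen's inequality, $\bar c\le\log(\kappa\varphi)$. By (7) and invariance of $\mu$,
$$\bar c(\exp b)\le\bar c(\exp(T\xi+b))+d\,\bar c(\exp T\xi).$$
Letting $T\to\infty$ gives $\bar c(\exp b)\le(d+1)\log(\kappa\varphi_\infty)$. Since $\bar c$ is $K$-bi-invariant, this bound holds on all of $G$. ∎

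## 6. Proof of Theorem A

We pass from a mean bound to a uniform bound by the argument of Ottaviani's maximal inequality.

Put $\delta(g,g')=c(g,g')+c(g',g)$. This function is symmetric and Γ-invariant, and satisfies the triangle inequality. By Corollary 5 and (7), $\int_Y\delta(g,gh)\,d\mu$ is bounded in $h$.

Choose a relatively compact, symmetric, open neighborhood $U$ of $1$ with $\Gamma U=G$. Consider the random walk $g_n=g_0h_1\cdots h_n$, where the $h_i$ are independent and uniformly distributed in $U$.

For every starting point $g_0$, the law of $\Gamma g_1$ has a density with respect to $\mu$ that is bounded independently of $g_0$. Also $\delta(g_0,g_1)$ is uniformly bounded, and $h_2\cdots h_n$ is independent of $g_1$. So there is $C_1>0$ with
$$\mathbb E\,\delta(g_0,g_n)\le C_1\quad\text{for all }g_0\in G,\ n\ge0.\tag{13}$$

Start the walk at $g_0=1$, and let $N$ be the first time at which $\delta(1,g_N)>4C_1$. By (13) and the Markov property,
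$$4C_1\,\mathbb P(N\le n)\le\mathbb E\,\delta(1,g_n)+\mathbb E\big[\mathbf 1_{N\le n}\,\delta(g_N,g_n)\big]\le2C_1.$$
Hence, with probability at least $1/2$,
$$\delta(g_n,g_{n'})\le8C_1\quad\text{for all }n,n'.\tag{14}$$

Fix $\gamma\in\Gamma$. Since $G$ is connected, the compact set $\overline U\gamma\overline U$ lies in $U^l$ for some $l\ge2$. The density of $h_1\cdots h_l$ is continuous and positive on $U^l$.

At each time $n$, choose $\gamma_n\in\Gamma$ with $g_n\in\gamma_nU$. Conditionally on the past, the event $g_{n+l}\in\gamma_n\gamma U$ has probability bounded below by a positive constant. It therefore occurs for some $n$ almost surely. In particular, it occurs on some path satisfying (14), and then
$$\delta(1,\gamma)=\delta(\gamma_n,\gamma_n\gamma)\le8C_1+2\sup_{h\in U}\delta(1,h).$$
This bound does not depend on $\gamma$. By (8), the degrees are bounded. ∎

## 7. Proofs of Theorem B and Corollary C

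We use two known results.

- **Regularization** (Weil; see Yang [Y, Theorem 1.2] for arbitrary characteristic). A subgroup of $\operatorname{Bir}(X)$ of bounded degree is birationally conjugate to a group of automorphisms of a projective variety $X'$.
- **Superrigidity and arithmeticity** (Margulis [Ma, Chapters VIII–IX]). Suppose a lattice in $G$ has a linear representation over $F$ with infinite image. Then $\operatorname{char}F=0$. The identity component of the Zariski closure of the image is semisimple, and each of its simple factors has the type of a simple factor of $\mathfrak g_{\mathbb C}$.

*Proof of Theorem B.* By Theorem A and regularization, we may assume $\rho(\Gamma)\subset\operatorname{Aut}(X')$. By (5), the graphs of these automorphisms have bounded degree in $X'\times X'$. They therefore form a bounded family, so $\rho(\Gamma)$ meets only finitely many components of $\operatorname{Aut}(X')$.

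Thus the image of some finite-index subgroup $\Gamma_0$ is Zariski dense in a connected algebraic group $\mathbf H\subset\operatorname{Aut}^0(X')$. By property (T), $\Gamma_0$ has finite abelianization, so $\mathbf H$ has no nontrivial abelian variety quotient. By Chevalley's theorem, $\mathbf H$ is linear.

Since $\rho(\Gamma)$ is infinite, Margulis's theorem shows that $\operatorname{char}F=0$ and that $\mathbf H$ has a simple factor $\mathbf S$ of the stated type. By functorial resolution of singularities, we may take $X'$ smooth.

Consider a closed $\mathbf S$-orbit in $X'$. There are two cases.

- It has positive dimension. Then it is a flag variety, so $d\ge m(G)$. If $d=m(G)$, the orbit is all of $X'$.
- It is a point $x$. The kernel of the action on $T_xX'$ is unipotent, so $\mathbf S$ acts nontrivially on this space. The orbit of a highest weight line in a nontrivial summand is a positive-dimensional flag variety in $\mathbb P(T_xX')$. Hence $d-1\ge m(G)$.

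In both cases $d\ge m(G)$, and equality forces $X'$ to be a flag variety. ∎

*Proof of Corollary C.* Suppose $d\le r$ and $\rho(\Gamma)$ is infinite. Since $r\le\ell(G)$, Theorem B applies and gives
$$r\ge d\ge m(G)\ge\operatorname{rank}\mathbf S\ge r.$$
So all these numbers are equal. By the last row of the table, $\mathbf S$ has type $A_r$, and its flag varieties of dimension $r$ are isomorphic to $\mathbb P^r$. Since $\mathfrak g$ has real rank $r$, it is $\mathfrak{sl}_{r+1}(\mathbb R)$ or $\mathfrak{sl}_{r+1}(\mathbb C)$. ∎
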